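\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ol}{\overline}
\newcommand{\hh}{\hat h}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

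\begin{document}

\title{The higher-dimensional elliptic Lehmer problem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This paper solves the higher-dimensional Lehmer problem for non-isotrivial elliptic curves over function fields of positive characteristic. For $n$ independent algebraic points generating a field of degree $D$, we prove that the product of the canonical heights is at least a constant times $D^{-2n/(n+1)}$, and that this order is attained. Thus the analogue of the David--Hindry conjecture fails for every $n\geq2$, and our inequality is its optimal replacement.

\subsection{The optimal exponent}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $K$ be a function field of one variable over $k$. Let $E$ be an elliptic curve over $K$ with $j(E)\notin k$. Denote by $\hh:E(\ol K)\to\RR$ the canonical height attached to the divisor $(O)$. Subvarieties are closed and integral over $K$; they need not be geometrically reduced or geometrically irreducible.

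We first recall the problem. Take $\ZZ$-linearly independent points $P_1,\dots,P_n\in E(\ol K)$, and put
\[
D=[K(P_1,\dots,P_n):K].
\]
One asks for the best lower bound for $\hh(P_1)\cdots\hh(P_n)$ in terms of $D$. Over number fields, David--Hindry \cite{DH00} conjectured the bound $c/D$, in parallel with the work of Amoroso--David \cite{AD99} on tori. The case $n=1$ is the elliptic Lehmer conjecture.

Over function fields, the best bound that we know in the literature is $\hh(P)\geq c\,[K(P):K]^{-2}$; see Hindry--Silverman \cite{HS90} and Silverman \cite{Sil24}. It gives $cD^{-2n}$ for the product. Ghioca \cite{Ghi10} treats purely inseparable points, and Looper--Yap \cite{LY26} prove uniformity results for small points over complex function fields.

Our first theorem holds for every $p$ and for all algebraic points, separable or not.

\begin{theorem}[Theorem \ref{main}]\label{intro main}
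There is a constant $c=c(E/K,n)>0$ such that any $\ZZ$-linearly independent points $P_1,\dots,P_n\in E(\ol K)$ satisfy
\[
\hh(P_1)^2\,\hh(P_2)\cdots\hh(P_n)\geq\frac{c}{D^2},
\]
and consequently
\[
\prod_{i=1}^n\hh(P_i)\geq c\,D^{-2n/(n+1)},\qquad
\sum_{i=1}^n\hh(P_i)\geq c\,D^{-2/(n+1)}.
\]
For every $E/K$ and $n$, each of the three inequalities is attained up to a constant factor by a sequence of $n$-tuples with $D\to\infty$.
\end{theorem}

The lower bounds also hold over global function fields, since extending the constant field does not increase $D$. For $n=1$ the exponent is the one predicted by Lehmer's conjecture. For $n\geq2$ it lies strictly between $1$ and $2$.

The extremal examples are simple: we divide $n$ fixed points by $p^a$. This costs degree $p^{an}$ for the separable part of the extension, but only $p^a$ for the inseparable part, which is shared by all the points. The work lies in showing that no points are smaller than these.

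\subsection{Subvarieties through a small point}

We deduce Theorem \ref{intro main} from a statement about subvarieties of every dimension. A \emph{lattice} is a free subgroup $\Lambda\subset E(\ol K)$ of finite rank $n\geq1$. As $E$ is non-isotrivial, $\sqrt{\hh}$ is a Euclidean norm on $\Lambda_\RR$. Denote its covolume by $\vol(\Lambda)$ and its successive minima by $\lambda_1(\Lambda)\leq\dots\leq\lambda_n(\Lambda)$.

The inclusion $\Lambda\subset E(\ol K)$ defines a closed point $P_\Lambda$ of degree $[K(\Lambda):K]$ on
\[
A_\Lambda=\Hom(\Lambda,E)\simeq E^n.
\]
The dual of the height form defines an ample real class $L_\Lambda$ on $A_\Lambda$; see \S\ref{polarization}.

\begin{theorem}[Theorem \ref{subvariety}]\label{intro subvariety}
There is a constant $c=c(E/K,n)>0$ with the following property. If $\Lambda$ is a lattice of rank $n$ with $\lambda_n(\Lambda)\leq1$, then every subvariety $X\subset A_\Lambda$ containing $P_\Lambda$ satisfies
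\[
\deg_{L_\Lambda}X\geq\frac{c}{\lambda_1(\Lambda)\vol(\Lambda)}.
\]
\end{theorem}

For the proof, we minimize a weighted degree over all sublattices and all subvarieties at once. The class $L_\Lambda$ is exactly compatible with passage to sublattices, so no constant is lost along the way. A minimal $X$ is cut out generically by equations of bounded height, and adjunction then bounds the canonical class of its integral model. If $X$ has positive dimension or is very inseparable, this bound produces a sublattice contradicting minimality. The remaining case is a closed point of bounded inseparable degree. It is excluded because the Frobenius twists of its multiples by powers of $p$ meet too often in a supersingular fiber.

Several ingredients come from earlier work. Frobenius congruences enter the Lehmer problem with Dobrowolski \cite{Dob79}; supersingular primes are used over number fields by Habegger \cite{Hab13} and Mello \cite{Mel26}. Amoroso--Viada \cite{AV09} apply the Hilbert function estimates of Chardin \cite{Cha89} and Chardin--Philippon \cite{CP99} to small points. The comparison of the differential of an inseparable point with a canonical class appears in Kim \cite{Kim97} and R\"ossler \cite{Ros15}.

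Finally, our examples are inseparable. They give no evidence against the David--Hindry bound for separable points or in characteristic zero, and we prove nothing in characteristic zero.

\section{Small points on integral models}

Theorems \ref{intro main} and \ref{intro subvariety} need only be proved for one pair $(K,E)$ over $k$. Indeed, after identifying $j$-invariants, any two pairs become isomorphic over a common finite extension. This rescales $\hh$ by a constant and changes degrees by bounded factors. (To restore the condition $\lambda_n\leq1$ after rescaling, one may enlarge $\Lambda$ by a bounded index.)

We choose the universal curve over the modular curve $X(\ell)$, where $\ell\in\{3,5\}$ and $\ell\neq p$. For a suitable power $q=r^2$ of $p$, we then have the following.
\begin{itemize}
\item $K=k(t)$ is the function field of $B=\PP^1_k$, and $E$ is defined over $\FF_q(t)$.
\item $E$ is semistable, and $K/k(j(E))$ is separable.
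\item The fiber at $t=0$ is a supersingular elliptic curve, and its $q$-Frobenius endomorphism is $[r]$.
\end{itemize}
From now on, constants denoted by $C$ or $C_i$ depend only on $p$ and $n$, unless another dependence is indicated.

For a power $Q$ of $p$, write $[Q]=\Ver_Q\circ\Fr_Q$, where $\Fr_Q:E\to E^{(Q)}$ raises the coordinates to the $Q$-th power. Since $E$ is ordinary, $\Ver_Q$ is \'etale and $E[Q](\ol K)\simeq\ZZ/Q$.

\subsection{Preliminary results}

Let $A=E^n$, and let $M$ be a very ample line bundle on $A$. For a closed subscheme $Z\subset A$, denote by $H(Z,e)$ the rank of the restriction map
\[
H^0(A,M^e)\longrightarrow H^0(Z,M^e).
\]
The next lemma is a variant of the estimates in \cite{Cha89,CP99}. We give a proof because $K$ is imperfect and we need non-reduced schemes.

\begin{lemma}\label{hilbert}
\begin{enumerate}[(1)]
\item A subvariety $X$ of dimension $d$ satisfies $H(X,e)\leq\binom{e+d}{d}\deg_MX$ for $e\geq0$.
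\item Let $Z$ be a closed subscheme of pure dimension $d$. Suppose that $Z$ is contained in the zero scheme of sections $u_1,\dots,u_{n-d}$ of $M^\delta$, where $\delta\geq1$, and that each component of $Z$ is a component of this zero locus. Then
\[
H(Z,e)\geq\binom{e-(n+1)\delta+d}{d}\deg_MZ,\qquad e\geq(n+1)\delta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we bound $h^0(X,M^e)$ by induction on $d$. The case $d=0$ is clear. If $d>0$, the generic hyperplane section $X'$, defined over a purely transcendental extension of $K$, is integral of the same degree. We have
\[
h^0(X,M^e)-h^0(X,M^{e-1})\leq h^0(X',M^e),\qquad h^0(X,M^{-1})=0.
\]
Summing over $e$ gives (1).

For (2), choose general $s_0,\dots,s_d\in H^0(A,M)$, and put $Z_0=Z\cap\{s_1=\dots=s_d=0\}$. This is a finite scheme of length $\deg_MZ$ in the Cohen--Macaulay locus of $Z$, and $s_0$ does not vanish on it. Its points are isolated in the zero scheme $W$ of the $n$ sections $u_1,\dots,u_{n-d},s_1,\dots,s_d$.

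Twist the Koszul complex of these sections by $M^{e_0}$, where $e_0=(n+1)\delta$. Its terms are sums of positive powers of $M$, so they have no higher cohomology \cite[\S16]{Mum70}. Its hypercohomology in degree zero is therefore a quotient of $H^0(A,M^{e_0})$. In the derived category the complex splits according to the connected components of $W$, and at an isolated point it resolves $\CO_W$. Hence $H^0(A,M^{e_0})$ surjects onto $H^0(Z_0,M^{e_0})$.

Lift a basis to sections $b_i$. Since $s_1,\dots,s_d$ is a regular sequence on $Z$ along $Z_0$, the sections
\[
b_i\,s_0^{a_0}\cdots s_d^{a_d},\qquad a_0+\dots+a_d=e-e_0,
\]
are linearly independent on $Z$.
\end{proof}

Next we construct integral models. All structure maps to $B$ are denoted by $f$, and twisting by $f^*\CO(a)$ is denoted by $(a)$. A vector bundle on $B$ is a direct sum of line bundles, which we call its \emph{summands}.

Let $\CE\to B$ be the minimal Weierstrass model of $E$, and let $S\subset B$ be the reduced divisor of bad places. We have $\omega_{\CE/B}=f^*\CH$, where the Hodge bundle $\CH$ has positive degree. For $N$ prime to $p$, let $\mu:\CE_N\to\CE$ be the normalization of $\CE$ in $[N]:E\to E$. Over $B\setminus S$, this is the map $[N]:\CE\to\CE$.

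Given positive integers $N_1,\dots,N_n$ prime to $p$, set
\[
\CA=\CE_{N_1}\times_B\dots\times_B\CE_{N_n},\qquad
\CM=\bigotimes_{i=1}^n\mathrm{pr}_i^*\mu^*\CO_\CE(3O).
\]
In the rest of this section, $M$ is the very ample line bundle $\CM|_A$. It is essential that the constants below do not depend on the $N_i$.

\begin{lemma}\label{model}
\begin{enumerate}[(1)]
\item The scheme $\CA$ is Cohen--Macaulay. There is a homomorphism $\omega_\CA\to\CO_\CA(C)$ which is an isomorphism on $A$.
\item For $e\geq1$, the summands of $f_*\CM^e$ have degree at least $-Ce$.
\item Let $y=(y_1,\dots,y_n)$ be a closed point of $A$ with $N_i^2\hh(y_i)\leq1$ for all $i$. Let $Y$ be the normalization of its closure in $\CA$. Then $\deg(\CM|_Y)\leq C\deg y$. In particular, the summands of $f_*(\CM^e|_Y)$ have degree at most $Ce$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Tate's uniformization, $K(E[N])/K$ is tame above $S$, and it is unramified elsewhere. The Galois closure of the cover $\mu$ has group an extension of $\mathrm{Gal}(K(E[N])/K)$ by $E[N]$. Thus its inertia groups in codimension one have order prime to $p$. The ramification divisor of $\mu$ is then at most $f^*S$, which gives
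\[
\omega_{\CE_N/B}\subset f^*(\CH\otimes\CO(S)).
\]
The normal surface $\CE_N$ is Cohen--Macaulay and flat over $B$. So is $\CA$, and $\omega_{\CA/B}$ is the tensor product of the pull-backs of the $\omega_{\CE_{N_i}/B}$. This proves (1).

We recall the facts on local heights that we need; see \cite[Ch.~11]{Lan83} and \cite[Ch.~VI]{Sil94}. Let $w$ be a valuation of $\ol K$ extending the normalized valuation of a place $v$ of $K$. Denote by $i_w(P)\geq0$ the local intersection number of $P$ with $O$ on $\CE$, and by $g_w$ the N\'eron function of $(O)$. Then $|g_w-i_w|\leq c_v$ for constants $c_v$ vanishing outside $S$. The weighted sum of the $g_w(P)$ over all places is $\hh(P)$. If a function $u$ has divisor $\sum n_i(T_i)$, then $w(u(P))-\sum n_ig_w(P-T_i)$ is independent of $P$.

These facts give
\[
\frac{\deg(\CM|_Y)}{\deg y}\leq3\sum_{i=1}^n\Big(N_i^2\hh(y_i)+\sum_vc_v\Big).
\]
A summand $\CO(a)$ of $f_*(\CM^e|_Y)$ gives a nonzero section of $\CM^e(-a)|_Y$. This proves (3).

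For (2), we may assume $n=1$, because the tensor product of the direct images from the factors maps to $f_*\CM^e$ by a generic isomorphism. Put $b=3e$. Then $H^0(E_{\ol K},M^e)$ is the space of functions with divisor at least $-b[N]^*(O)$. Decompose it into eigenspaces for translation by $E[N]$. The functions in one eigenspace have divisors
\[
[N]^*\big((T_1)+\dots+(T_b)-b(O)\big),
\]
where the $T_i$ run through all tuples with a given sum in $E[N]$. Tuples of torsion points of order prime to $p$ are Zariski dense among these. The corresponding functions $s$ therefore span $H^0(E_{\ol K},M^e)$.

Fix such an $s$. We may assume that it is defined over an extension $K'=k(B')$ generated by torsion of order prime to $p$. As $s^N$ is a pull-back under $[N]$, there are constants $\gamma_w$ with
\[
w(s(P))=\sum_{i=1}^bg_w(NP-T_i)-b\,g_w(NP)+\gamma_w.
\]
The product formula at a torsion point $P$ outside the divisor of $s$ shows that the weighted sum of the $\gamma_w$ is zero. Moreover,
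\[
w(s(P))+b\,i_w(NP)\geq\gamma_w-2bc_v
\]
for all $P$ outside that divisor. This bounds the order of $s$ along each vertical component of the normalization of $\CE_N\times_BB'$. Outside $S$ the fibers are smooth and these orders are integers, so rounding causes a loss only above $S$. Hence $s$ is a regular section of $\CM^e\otimes f^*\CO(G)$ on the normalization, for a divisor $G$ on $B'$ with $\deg G\leq Ce[K':K]$.

By the trace pairing, the different of $B'/B$ multiplies the structure sheaf of the normalization into that of $\CE_N\times_BB'$. This different is at most the pull-back of $S$. After enlarging $G$ accordingly, $s$ becomes a section of $(f_*\CM^e)_{B'}\otimes\CO(G)$. Every summand of $f_*\CM^e$ receives a nonzero component of some $s$, so its degree is at least $-Ce$.
\end{proof}

\subsection{Admissible points}

Put $\delta=(n+1)^n$. Fix an integer $m\geq2(n+1)\delta$, depending only on $n$, such that
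\begin{equation}\label{choice of m}
4\binom{m-2(n+1)\delta+d}{d}\geq3\binom{m+d}{d},\qquad0\leq d\leq n.
\end{equation}
Set $C_0=\binom{m+n}{n}+n(m+2)$ and $\CW=f_*\CM^m$. Fix an integer $C_1\geq1$ bounding the constants $Ce$ of Lemma \ref{model} for $e\leq m$.

Let $U\subset A$ be a reduced closed subscheme of pure dimension $d<n$. We call a closed point $y\in U$ \emph{admissible for $U$} if
\begin{enumerate}[(a)]
\item $N_i^2\hh(y_i)\leq1$ for all $i$;
\item every subvariety $X'\subset A$ containing $y$ with $\dim X'\neq d$ satisfies
\[
\deg_MX'>C_0\deg_MU.
\]
\end{enumerate}

\begin{lemma}\label{isolation}
Suppose that every component of $U$ contains a point admissible for $U$. Then there are $n-d$ sections of $M^\delta$ vanishing on $U$ such that every component of $U$ is a component of their zero locus.
\end{lemma}

\begin{proof}
For $0\leq i\leq n-d$, we construct $i$ sections of $M^{(n+1)^i}$ vanishing on $U$ with the following property: every component $X'$ of their zero locus which contains a component of $U$ has dimension $n-i$. There is nothing to do for $i=0$.

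Suppose that this is done for some $i<n-d$, and put $e=(n+1)^{i+1}\leq m$. For each such $X'$, Lemma \ref{hilbert} and (b) give
\[
H(X',e)\geq\deg_MX'>C_0\deg_MU\geq H(U,e).
\]
Since $K$ is infinite, some section of $M^e$ vanishes on $U$ and on none of the $X'$. Add it to the $(n+1)$-st powers of the previous sections. At $i=n-d$, we take powers once more to reach $M^\delta$.
\end{proof}

The first consequence of admissibility restricts the points of high Frobenius twists of $E$.

\begin{proposition}\label{descent}
There is a power $Q_0\geq p$ of $p$, depending only on $p$ and $n$, with the following property. Let $X\subsetneq A$ be a subvariety with an admissible point, and put $F=K(X)$. If $Q\geq Q_0$ is a power of $p$, then every point of $E^{(Q)}(F)$ has coordinates in $F^p$.
\end{proposition}

\begin{proof}
Let $y$ be the admissible point, and let $Y$ be the normalization of its closure. Put $d=\dim X$, and let $\CX$ be the closure of $X$ in $\CA$.

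\medskip\noindent\emph{Step 1: equations of bounded height.}
Let $\CI\subset\CW$ be the subbundle of sections vanishing on $X$. By (b), a section of $M^m$ vanishing at $y$ vanishes on $X$. Thus $\CW/\CI$ embeds in $f_*(\CM^m|_Y)$. Its rank is $H=H(X,m)$, and its degree is at most $C_1H$.

Write $\CI=\CI_+\oplus\CI_-$, where $\CI_+$ is the sum of the summands of degree at least $-6C_1$. Let $H_-$ be the rank of $\CI_-$. Since $\CW/\CI_+$ is a quotient of $\CW$, we have
\[
-C_1(H+H_-)\leq\deg(\CW/\CI_+)\leq C_1H-6C_1H_-.
\]
It follows that $H_-\leq2H/5$.

We claim that the sections in $\CI_+$ generate the maximal ideal $\mathfrak m$ of $\CO_{A,X}$. Otherwise they lie in an ideal $\mathfrak q\supset\mathfrak m^2$ of colength two. Let $Z$ be the schematic closure of $\Spec(\CO_{A,X}/\mathfrak q)$. Then
\[
H(Z,m)\leq H+H_-\leq\frac75\binom{m+d}{d}\deg_MX.
\]
On the other hand, the squares of the sections in Lemma \ref{isolation} vanish on $Z$, and $\deg_MZ=2\deg_MX$. Lemma \ref{hilbert}(2) and \eqref{choice of m} give
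\[
H(Z,m)\geq\frac32\binom{m+d}{d}\deg_MX.
\]
This contradiction proves the claim.

As $\CI_+(6C_1)$ is globally generated, we obtain
\[
u_1,\dots,u_{n-d}\in H^0(\CA,\CM^m(6C_1))
\]
which vanish on $\CX$ and form a regular system of parameters at its generic point.

\medskip\noindent\emph{Step 2: adjunction.}
The Koszul complex of the $u_i$ maps to $\CO_\CX$. Apply $R\mathcal Hom(-,\omega_\CA)$, take cohomology in degree $n-d$, and restrict to $\CX$. Since $\CA$ is Cohen--Macaulay, this and Lemma \ref{model}(1) yield a map
\begin{equation}\label{adjunction}
\omega_\CX=\mathcal Ext^{n-d}(\CO_\CX,\omega_\CA)\longrightarrow\CM^{(n-d)m}(C)|_\CX.
\end{equation}
It is an isomorphism at the generic point, where the Koszul complex is a resolution.

\medskip\noindent\emph{Step 3: the differential of a point.}
Suppose that $R\in E^{(Q)}(F)$ has a coordinate outside $F^p$, where $Q\geq p$. The Weierstrass coefficients of $E^{(Q)}$ are $Q$-th powers, so they have zero differential. The pull-back of an invariant differential by $R$ is therefore a well-defined element $\nu\in\Omega_{F/k}$. The differentials of both coordinates of $R$ are multiples of $\nu$, so $\nu\neq0$.

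Let $\widetilde\CX$ be the normalization of $\CX$. We use the $Q$-th powers of local minimal Weierstrass equations of $E$. Then $\nu$ is a rational section of $\Omega^1_{\widetilde\CX/k}\otimes f^*\CH^{-Q}$. It is regular along each prime divisor not lying above $S$, since $R$ extends there to a section of an elliptic scheme.

Along a prime divisor above $S$, pass to the completion. There $E^{(Q)}$ is a Tate curve. Its parameter and the coefficients of the integral change of variables are $Q$-th powers. If $R$ corresponds to an element $z$ of the multiplicative group, differentiating the Tate series shows that $\nu$ is a unit times $dz/z$. So $\nu$ has at most a simple pole. Thus $\nu$ is regular in codimension one as a section of
\[
\Omega^1_{\widetilde\CX/k}\otimes f^*(\CH^{-Q}\otimes\CO(S)).
\]

The global sections of $\CM(C_1+1)$ span $H^0(A,M)$ over $K$, and $t$ is among their ratios. Their ratios on $\CX$ therefore generate $F$ over $k$. As $\Omega_{F/k}$ has dimension $d+1$, we can choose such sections $s_0,\dots,s_d$ with
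\[
\eta=s_0^{2d}\cdot\nu\wedge d(s_1/s_0)\wedge\dots\wedge d(s_d/s_0)\neq0.
\]
Each $s_0^2\,d(s_i/s_0)$ is regular, and $\deg\CH\geq1$. Hence $\eta$ gives a nonzero global section of $\omega_{\widetilde\CX}\otimes\CM^{2d}(C-Q)$. The trace to $\omega_\CX$, followed by \eqref{adjunction}, turns it into a nonzero section of
\[
\CM^{(n-d)m+2d}(C-Q)|_\CX,
\]
after enlarging $C$.

This section does not vanish at $y$. This is clear for $d=0$, and for $d>0$ it follows from (b) because $(n-d)m+2d\leq C_0$. The line bundle therefore has nonnegative degree on $Y$. By Lemma \ref{model}(3), $Q$ is bounded in terms of $p$ and $n$. Take $Q_0$ beyond this bound.
\end{proof}

The second consequence uses the supersingular fiber. Since $E$ is defined over $\FF_q(t)$, the automorphism $a\mapsto a^q$ of $k$ induces an automorphism $\sigma$ of the scheme $A$. It preserves degrees, canonical heights of coordinates, and numerical classes. Put
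\[
\varphi=[r]\circ\sigma:A\longrightarrow A.
\]
This map extends over a neighborhood of $t=0$. On the fiber $\CA_0$ at $t=0$, it is the absolute $q$-Frobenius. In particular, it maps every closed subscheme of $\CA_0$ into itself.

\begin{proposition}\label{contact}
There is a constant $C_2$ with the following property. Let $y\in A$ be a non-torsion closed point, and let $U=\{y,\varphi(y),\dots,\varphi^{J-1}(y)\}$. If every point of $U$ is admissible for $U$, then
\[
\sum_{j=0}^{J-1}\deg\varphi^j(y)\leq C_2\deg y.
\]
\end{proposition}

\begin{proof}
The points $\varphi^j(y)$ are distinct, since their heights are distinct. Let $Y_j$ be the normalization of the closure of $\varphi^j(y)$, and set
\[
\CV=\bigoplus_jf_*(\CM^m|_{Y_j}).
\]
Its rank $R$ is the sum to be bounded. By Lemma \ref{isolation} and Lemma \ref{hilbert}(2), the image $\CV'$ of $\CW\to\CV$ also has rank $R$. Lemma \ref{model} gives
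\begin{equation}\label{colength}
\mathrm{length}(\CV/\CV')=\deg\CV-\deg\CV'\leq2C_1R.
\end{equation}

Let $Z\subset\CA_0$ be the fiber at $t=0$ of the closure of $y$. It has length $\deg y$. Let $I$ be its ideal in $\CA$, and let $\mathfrak a$ be its ideal in $\CA_0$. Since $\varphi$ maps $Z$ into itself, the pull-back of $I$ to $Y_0$ through $\varphi^j$ is divisible by $t$ near $t=0$. This map factors through the normal curve $Y_j$. Hence $I\CO_{Y_j}\subset t\CO_{Y_j}$ near $t=0$, for every $j$.

Trivialize $\CM$ near the finite set $Z$. For $e\geq1$, the image of $\CV'$ in $\CV/t^e\CV$ then lies in the image of $\CO_\CA/(I^e,t^e)$. Its length is at most $e\cdot\mathrm{length}(\CO_{\CA_0}/\mathfrak a^e)$.

Lech's inequality \cite{Lec60} says that an ideal of finite colength in a regular local ring of dimension $n$ has multiplicity at most $n!$ times its colength. At each point of $Z$, a minimal reduction of $\mathfrak a$ is a parameter ideal whose colength is that multiplicity. Taking its $e$-th power, we find
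\[
\mathrm{length}(\CO_{\CA_0}/\mathfrak a^e)\leq n!\binom{e+n-1}{n}\deg y\leq(e+n)^n\deg y.
\]
Together with \eqref{colength}, this gives
\[
eR-e(e+n)^n\deg y\leq2C_1R.
\]
For $e=4C_1$, we obtain $R\leq2(4C_1+n)^n\deg y$.
\end{proof}

\section{The lower bounds}

\subsection{The polarization of a lattice}\label{polarization}

Let $\Lambda$ be a lattice of rank $n$. Each $z\in\Lambda$ defines a homomorphism $A_\Lambda\to E$. Denote by $\theta(z)$ the numerical class of the pull-back of $(O)$. By the theorem of the cube, $\theta$ is quadratic, so it extends to $\Lambda_\RR$. Each $\theta(z)$ is nef, first for integral $z$ and then for real $z$ by scaling and continuity. (Guo--Yuan \cite[\S2]{GY25} obtain the nef classes on the product of a curve and its Jacobian in the same way.) For an orthonormal basis $e_1,\dots,e_n$ of $\Lambda_\RR$, define
\[
L_\Lambda=\theta(e_1)+\dots+\theta(e_n).
\]
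This class is independent of the orthonormal basis. We use two properties of it.

First, let $\Lambda'\subset\Lambda$ have finite index, and let $\pi:A_\Lambda\to A_{\Lambda'}$ be the restriction map. Then $\pi(P_\Lambda)=P_{\Lambda'}$ and $\pi^*L_{\Lambda'}=L_\Lambda$. For every subvariety $X$, it follows that
\begin{equation}\label{projection}
\deg_{L_\Lambda}X=[K(X):K(\pi X)]\cdot\deg_{L_{\Lambda'}}\pi X.
\end{equation}

Second, choose a Minkowski reduced basis $z_1,\dots,z_n$ of $\Lambda$. Then $\hh(z_i)\leq C\lambda_n(\Lambda)^2$, and $\hh(\sum a_iz_i)$ is comparable to $\sum a_i^2\hh(z_i)$, with constants depending only on $n$. Passing to the dual forms gives
\begin{equation}\label{comparison}
C^{-1}L_\Lambda\leq\sum_{i=1}^n\frac{\theta(z_i)}{\hh(z_i)}\leq CL_\Lambda,
\end{equation}
where an inequality means that the difference is nef. In particular, $L_\Lambda$ is ample.

\subsection{Degrees of subvarieties}

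We can now prove Theorem \ref{intro subvariety}, which we restate.

\begin{theorem}[Theorem \ref{intro subvariety}]\label{subvariety}
There is a constant $c>0$ such that, for every lattice $\Lambda$ of rank $n$ with $\lambda_n(\Lambda)\leq1$ and every subvariety $X\subset A_\Lambda$ containing $P_\Lambda$,
\[
\lambda_1(\Lambda)\vol(\Lambda)\deg_{L_\Lambda}X\geq c.
\]
\end{theorem}

\begin{proof}
We argue by induction on $n$. With the constants of Propositions \ref{descent} and \ref{contact}, set $Q=pQ_0$ and fix an integer
\[
J>C_2(pQ)^{n+1}.
\]
Let $\rho\geq p$ be a constant, to be chosen in Step 2 in terms of $p$ and $n$. For a pair $(\Lambda,X)$ as in the statement, with $d=\dim X$, put
\[
\Psi(\Lambda,X)=\rho^{-d(d+1)}\,\lambda_1(\Lambda)\vol(\Lambda)\deg_{L_\Lambda}X.
\]

The given lattice has finitely many sublattices of rank $n$ with $\lambda_n\leq1$, because their covolumes are at most $1$. For each of them, the degrees of subvarieties take finitely many values below any bound, as an ample real class is a positive combination of ample integral classes. So $\Psi$ attains a minimum on the pairs formed from these sublattices. Among the minimizing pairs, choose one with the largest covolume, and rename it $(\Lambda,X)$. It suffices to bound $\Psi(\Lambda,X)$ from below. Write $A,L,P,\lambda_i$ for $A_\Lambda,L_\Lambda,P_\Lambda,\lambda_i(\Lambda)$.

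\medskip\noindent\emph{Step 1: two cases where the bound holds.}
If $d=n$, then $\deg_LX=n!\vol(\Lambda)^{-2}$. The bound follows from $\vol(\Lambda)\leq\lambda_1\cdots\lambda_n\leq\lambda_1$.

Suppose that $d<n$ and $\lambda_n\geq\rho^{-n}$. If $n=1$, then $X$ is a closed point and the bound is clear. If $n\geq2$, let $\Lambda'$ be the saturation of the span of vectors attaining the first $n-1$ minima. By Minkowski's second theorem,
\[
C^{-1}\rho^{-n}\leq\frac{\vol(\Lambda)}{\vol(\Lambda')}\leq1.
\]
Let $\pi:A\to A_{\Lambda'}$ be the projection. The class $L-\pi^*L_{\Lambda'}$ is nef, and $L$ has degree $(\vol(\Lambda')/\vol(\Lambda))^2\geq1$ on the fibers of $\pi$. Either $X\to\pi X$ is generically finite or $X=\pi^{-1}(\pi X)$. In both cases $\deg_LX\geq\deg_{L_{\Lambda'}}\pi X$. As $\lambda_1(\Lambda')=\lambda_1$, the induction hypothesis gives the bound.

From now on we assume that $d<n$ and $\lambda_n<\rho^{-n}$, and we derive a contradiction.

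\medskip\noindent\emph{Step 2: consequences of minimality.}
Let $\Lambda'\subset\Lambda$ have index $p$. It contains $p\Lambda$, so $\lambda_n(\Lambda')\leq1$. Our choice of the pair gives $\Psi(\Lambda',\pi X)>\Psi(\Lambda,X)$. By \eqref{projection}, this means
\begin{equation}\label{no drop}
[K(X):K(\pi X)]<p\,\frac{\lambda_1(\Lambda')}{\lambda_1(\Lambda)}\leq p^2.
\end{equation}

Next we produce admissible points. Identify $A$ with $E^n$ by a reduced basis $z_1,\dots,z_n$. Put $s=\rho^{-2d-1}$, and let $N_i$ be the least positive integer prime to $p$ with $N_i^2\hh(z_i)\geq s$. As $\hh(z_i)\leq Cs$, we have $N_i^2\hh(z_i)\leq Cs$. By \eqref{comparison}, the corresponding line bundle $M$ satisfies
\[
C^{-1}sL\leq M\leq CsL.
\]
If $X'$ is a subvariety through $P$ of dimension $d'\neq d$, then $\Psi(\Lambda,X')\geq\Psi(\Lambda,X)$. Therefore
\begin{equation}\label{gap}
\frac{\deg_MX'}{\deg_MX}\geq C^{-1}s^{d'-d}\rho^{d'(d'+1)-d(d+1)}
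=C^{-1}\rho^{(d'-d)^2}\geq C^{-1}\rho.
\end{equation}

Let $h$ be one of the finite flat maps $[Q],\varphi^0,\dots,\varphi^{J-1}$. It changes heights of points and degrees of subvarieties by factors bounded independently of $\rho$. Every subvariety through $h(P)$ is the image of a subvariety of the same dimension through $P$. In view of \eqref{gap} and $N_i^2\hh(z_i)\leq C/\rho$, we can therefore fix $\rho$ so large that the following hold.
\begin{itemize}
\item The point $[Q]P$ is admissible for $[Q]X$.
\item If $d=0$, every point of $U=\{P,\varphi(P),\dots,\varphi^{J-1}(P)\}$ is admissible for $U$.
\end{itemize}

\medskip\noindent\emph{Step 3: closed points of bounded inseparable degree.}
Put $F=K(X)$. Suppose that $d=0$, and let $p^a$ be the inseparable degree of $F/K$. As $K$ is a function field of one variable over a perfect field,
\begin{equation}\label{inseparable}
K^{1/p^a}\subset F\subset(K^{\sep})^{1/p^a}.
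\end{equation}
If $E$ has a point of order $p^b$ over a field, then $j(E)$ is a $p^b$-th power in that field, because $E$ is the $p^b$-th Frobenius twist of its quotient by that point. Since $j(E)$ is not a $p$-th power in $K^{\sep}$, there are at most $p^a$ points of $p$-power order in $E((K^{\sep})^{1/p^a})$.

The conjugates of a geometric point of $P$ over $K([r^j]P)$ differ from it by $n$-tuples of such points. Hence
\[
\deg\varphi^j(P)=\deg[r^j]P\geq p^{-a(n+1)}\deg P.
\]
If $p^a\leq pQ$, this contradicts Proposition \ref{contact} by the choice of $J$. We conclude that either $d>0$, or $d=0$ and $p^a\geq p^2Q$.

In both cases there is a field $\Omega$, with $F\subset\Omega\subset\ol F$, such that
\begin{equation}\label{Omega}
K^{\sep}\subset\Omega^{p^2Q},\qquad F\not\subset\Omega^p.
\end{equation}
For $d>0$, take $\Omega=F\ol K$; it is imperfect, being finitely generated of positive transcendence degree over $\ol K$. For $d=0$, take $\Omega=(K^{\sep})^{1/p^a}$ and use \eqref{inseparable}.

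\medskip\noindent\emph{Step 4: the group of translations.}
View the generic point of $X$ as a homomorphism $\xi:\Lambda\to E(F)$. Put
\[
F_0=K(Q\xi)=K([Q]X),\qquad\Gamma=\mathrm{Aut}(\ol F/F_0).
\]
The group $\Gamma$ acts on $E[Q](\ol K)$ by a character $\chi:\Gamma\to(\ZZ/Q)^\times$. Consider the subgroup
\[
G=\{\tau\xi-\xi:\tau\in\ker\chi\}\subset\Hom(\Lambda,E[Q](\ol K)).
\]

Let $T=\tau\xi-\xi\in G$ have order $p$, with $\tau\in\ker\chi$. Then $\Lambda'=\ker T$ has index $p$, and $\tau$ fixes $K(\pi X)=K(\xi(\Lambda'))$. The points $\tau^i\xi=\xi+iT$ are $p$ distinct conjugates of $\xi$ over this field. Thus
\begin{equation}\label{separable drop}
[F:K(\xi(\ker T))]_{\sep}\geq p.
\end{equation}
By \eqref{no drop}, $\ker T$ contains no shortest vector of $\Lambda$. Evaluation at a shortest vector therefore embeds $G[p]$ in $E[p](\ol K)\simeq\ZZ/p$. So $G$ is cyclic.

\medskip\noindent\emph{Step 5: descent by Frobenius.}
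Let $\Lambda_0\subset\Lambda$ be the common kernel of the elements of $G$. We claim that
\begin{equation}\label{flat}
\xi(\Lambda_0)\subset E(\Omega^p).
\end{equation}

First note that $p$ kills $H^1(\Delta,\ZZ/Q)$ for every subgroup $\Delta\subset(\ZZ/Q)^\times$. Indeed, let $\Delta_1$ be the intersection of $\Delta$ with $1+2p(\ZZ/Q)$. It is generated by an element $1+p^i$ of order $Q/p^i$. Its norm acts on $\ZZ/Q$ as a unit times $Q/p^i$, so $H^1(\Delta_1,\ZZ/Q)=0$. The index $[\Delta:\Delta_1]$ divides $p-1$ if $p$ is odd, and divides $2$ if $p=2$. Restriction and corestriction give the assertion.

Now take $z\in\Lambda_0$. The cocycle $\tau\mapsto\tau\xi(z)-\xi(z)$ vanishes on $\ker\chi$, so it comes from $\chi(\Gamma)$. Hence there is $T_0\in E[Q](\ol K)$ such that $p\xi(z)-T_0$ is fixed by $\Gamma$. Set
\[
R=\Fr_Q(p\xi(z)-T_0).
\]
This point is fixed by $\Gamma$. It is also separable over $F_0$, because $\Ver_Q$ is \'etale and $\Ver_Q(R)=pQ\xi(z)\in E(F_0)$. Thus $R\in E^{(Q)}(F_0)$.

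Apply Proposition \ref{descent} to $[Q]X$. It shows that the coordinates of $R$ are the $p$-th powers of those of a point of $E^{(Q/p)}(F_0)$. As $Q/p=Q_0$, it applies to this point too. So $R$ has coordinates in $F_0^{p^2}$. Since $F_0\subset KF^Q\subset\Omega^Q$, we obtain
\[
p\xi(z)-T_0\in E(\Omega^{p^2}).
\]
The point $\Fr_Q(T_0)$ lies in $\ker\Ver_Q$ and is defined over $K^{\sep}$. By \eqref{Omega}, $T_0$ belongs to $E(\Omega^{p^2})$, and therefore so does $p\xi(z)$.

As $\Ver_p$ is \'etale, the coordinates of $\Fr_p(\xi(z))$ are separable over $\Omega^{p^2}$. They also lie in $\Omega$, which is purely inseparable over $\Omega^{p^2}$. So they lie in $\Omega^{p^2}$, and \eqref{flat} follows.

Finally, put $\Lambda'=\Lambda_0+p\Lambda$. We have $\xi(p\Lambda)\subset E(KF^p)\subset E(\Omega^p)$. Together with \eqref{flat}, this gives $K(\xi(\Lambda'))\subset\Omega^p$. As $F\not\subset\Omega^p$, the extension $F/K(\xi(\Lambda'))$ is not separable. In particular $\Lambda'\neq\Lambda$, so the cyclic group $G$ is nontrivial, and $\Lambda'=\ker T$ for an element $T\in G$ of order $p$. By \eqref{separable drop}, the separable and inseparable degrees of this extension are both at least $p$. Its degree is then at least $p^2$, contradicting \eqref{no drop}.
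\end{proof}

\subsection{Heights of independent points}

\begin{theorem}[Theorem \ref{intro main}]\label{main}
There is a constant $c=c(E/K,n)>0$ such that any $\ZZ$-linearly independent points $P_1,\dots,P_n\in E(\ol K)$, generating an extension of degree $D$, satisfy
\[
\hh(P_1)\prod_{i=1}^n\hh(P_i)\geq cD^{-2},\qquad
\prod_{i=1}^n\hh(P_i)\geq cD^{-2n/(n+1)},\qquad
\sum_{i=1}^n\hh(P_i)\geq cD^{-2/(n+1)}.
\]
Each inequality is attained up to a constant factor along a sequence with $D\to\infty$.
\end{theorem}

\begin{proof}
Let $\Lambda$ be the lattice generated by the $P_i$, with successive minima $\lambda_i$. Then
\[
\hh(P_1)\prod_{i=1}^n\hh(P_i)\geq(\lambda_1^2\lambda_2\cdots\lambda_n)^2.
\]
The first inequality is therefore trivial if $\lambda_1>1$. Otherwise, let $l$ be the largest index with $\lambda_l\leq1$, and let $\Lambda'$ be generated by independent vectors attaining $\lambda_1,\dots,\lambda_l$. Theorem \ref{subvariety}, applied to the closed point $P_{\Lambda'}$, gives
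\[
D\geq[K(\Lambda'):K]\geq\frac{c}{\lambda_1\vol(\Lambda')}\geq\frac{c}{\lambda_1^2\lambda_2\cdots\lambda_n}.
\]
This proves the first inequality. For the second, order the points so that $\hh(P_1)$ is the smallest height; then $\hh(P_1)\leq(\prod_i\hh(P_i))^{1/n}$. The third follows from the inequality between the arithmetic and geometric means.

For sharpness, recall that $E(\ol K)$ has infinite rank \cite{FJ74}. Fix independent points $R_1,\dots,R_n$, defined over a finite extension $K'$ of $K$. Given integers $a_1\geq\dots\geq a_n\geq0$, choose $P_i$ with $p^{a_i}P_i=R_i$. Then $\hh(P_i)=p^{-2a_i}\hh(R_i)$.

The point $\Fr_{p^{a_i}}(P_i)$ lies above $R_i$ under the \'etale isogeny $\Ver_{p^{a_i}}$, which has degree $p^{a_i}$. These $n$ points thus generate an extension $K''/K'$ of degree at most $p^{a_1+\dots+a_n}$. All the $P_i$ are defined over $(K'')^{1/p^{a_1}}$, which has degree $p^{a_1}$ over $K''$. Hence
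\[
D\leq[K':K]\,p^{2a_1+a_2+\dots+a_n},
\]
while $\hh(P_1)\prod_i\hh(P_i)$ is a constant times $p^{-2(2a_1+a_2+\dots+a_n)}$. So the first inequality is attained up to a constant for every choice of the $a_i$.

Taking $a_1=\dots=a_n=a$ gives the same conclusion for the other two inequalities. The first inequality shows that $D\to\infty$ as $a\to\infty$.
\end{proof}

\end{document}
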